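\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,booktabs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}
\allowdisplaybreaks

\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\DD{\mathcal{D}}
\def\FF{\mathcal{F}}
\def\HH{\mathcal{H}}
\def\NN{\mathcal{N}}
\def\CC{\mathcal{C}}
\def\VV{\mathcal{V}}
\def\En{\mathsf{H}}
\def\one{\mathbf{1}}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Zabrodin--Wiegmann determinant at every temperature]{The Zabrodin--Wiegmann determinant for planar Coulomb gases at every temperature}
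\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the free energy of the two-dimensional Coulomb gas at an arbitrary inverse temperature $\beta>0$, for regular droplets of any topology. The equilibrium density turns each component of the droplet into a Riemannian surface. We prove that, up to $o(1)$, the free energy is a sum of explicit terms and of one remainder per component, which depends only on the isometry class of that surface. (For a disconnected droplet, the number of particles in each component is prescribed.) The explicit terms contain the spectral determinant and the Dirichlet energy predicted by Zabrodin and Wiegmann. We also prove that isometric components have the same local statistics, in the bulk and at the edge. No assumption is made on the phase of the gas.
\end{abstract}

\maketitle

\section{Introduction}

Fix an inverse temperature $\beta>0$ and a potential $V:\C\to\R\cup\{+\infty\}$. The planar Coulomb gas with $N$ particles is the probability measure
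\begin{equation}\label{gas}
\frac{1}{Z_N(V)}\prod_{i<j}|z_i-z_j|^\beta\prod_{i=1}^N e^{-\frac{\beta N}{2}V(z_i)}\,dA(z_i),\qquad dA=\frac{d^2z}{\pi},
\end{equation}
and $\log Z_N(V)$ is its free energy. We write $\Delta=\partial\bar\partial$, $\nabla^2=4\Delta$ and $G(z,w)=G(z-w)=-\log|z-w|$. For a measure $\lambda$, the function $G\lambda$ is its logarithmic potential and $\lambda(f)=\int f\,d\lambda$.

For large $N$ the particles are distributed according to the equilibrium measure $\mu$, which minimises $\la\mu,G\mu\ra+\mu(V)$ among probability measures \cite{ST97}. We denote the minimum by $I_V$. The support $S$ of $\mu$ is the droplet, and for the potentials considered here $d\mu=\varrho\,\one_S\,dA$ with $\varrho=\Delta V$.

Byun, Charlier and Moreillon \cite{BCM26} computed the droplet of the truncated unitary ensemble with a point charge, and showed that its topology changes with the parameters. One of their motivations is a long-standing question: how do the topology and the shape of $S$ enter the free energy? Jancovici, Manificat and Pisani \cite{JMP94} predicted that the coefficient of $\log N$ is governed by the Euler characteristic. Zabrodin and Wiegmann \cite{ZW06} predicted that the constant term contains the determinant of the Laplacian on the complement of $S$, together with a Dirichlet energy whose coefficient depends on $\beta$.

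For $\beta=2$ and connected droplets, these predictions were recently proved by Byun, Hedenmalm, Wennman and Yoo \cite{BHWY26}, using orthogonal polynomials. For general $\beta$, the known expansions stop at order $N$ \cite{LS17,BBNY19,AS21}. There is a physical reason for this. The gas is expected to crystallise at large $\beta$, and the derivation in \cite{ZW06} assumes that it is a liquid.

In this work, we isolate a part of the prediction that does not depend on the phase, and prove it for every $\beta>0$. The metric $\varrho|dz|^2$ makes each component of $S$ a Riemannian surface with boundary. Some terms of the predicted expansion depend only on these abstract surfaces; we call them intrinsic. The others depend on how the surfaces are placed in the plane. We show that all terms of the second kind are exactly as predicted, up to $o(1)$. We do not compute the intrinsic part. Table~\ref{table} gives an overview.

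\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{lll}
\toprule
Quantity & Statement, for every $\beta>0$ & Result\\
\midrule
Free energy, $S$ connected & explicit terms $+$ intrinsic remainder & Theorem~\ref{Thm_connected}\\
Free energy, $S$ disconnected & the remainders of the components add & Theorem~\ref{Thm_general}\\
Bulk and edge statistics & depend only on the isometry class & Theorem~\ref{Thm_local}\\
\bottomrule
\end{tabular}
\caption{Overview of the results.}\label{table}
\end{table}

\section{Main results}

\begin{defn}[Regular potentials]
Let $V$ be lower semicontinuous, with $\liminf_{z\to\infty}V(z)/\log|z|^2>1$. Put $\zeta=V+2G\mu-\mathsf C$, where $\mathsf C$ is the Euler--Lagrange constant. We call $V$ \emph{regular} if
\begin{itemize}
\item $V$ is real-analytic and $\Delta V>0$ in a neighbourhood of $S$;
\item $\partial S$ is a finite union of disjoint regular analytic Jordan curves;
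\item $\zeta>0$ on $\C\setminus S$.
\end{itemize}
\end{defn}

These are the off-criticality conditions of \cite{BHWY26}. The droplet may have any number of components and holes.

\begin{defn}[The explicit terms]
For a smooth function $f$ on $S$, let $f^S$ be its bounded harmonic extension to $\C\setminus S$. Put
\[
\DD(f,g)=\int_\C\nabla f^S\cdot\nabla g^S\,d^2z,\qquad \DD(f)=\DD(f,f).
\]
Choose a smooth conformal metric on the Riemann sphere $\widehat\C$, and set
\[
\HH(S)=\log\frac{\det'(\widehat\C)}{\operatorname{Area}(\widehat\C)\,\det(S^\circ)\,\det(\widehat\C\setminus S)} .
\]
Here $\det$ is the zeta-regularised determinant of the Laplace--Beltrami operator with Dirichlet conditions, and $\det'$ omits the zero mode. By the Polyakov--Alvarez formula \cite{OPS88}, $\HH(S)$ does not depend on the metric. With $L=\log\varrho$ and $E_V=\mu(L)$, we define
\begin{align}
M_N(V)&=-\frac\beta2 I_VN^2-\Big(1-\frac\beta4\Big)N(\log N+E_V),\label{def M}\\
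\FF(V)&=\frac12\HH(S)+\frac{(4-\beta)^2}{64\pi\beta}\,\DD(L).\label{def F}
\end{align}
\end{defn}

\begin{defn}[The intrinsic remainder]
Let $S_1,\dots,S_m$ be the components of $S$, and let $\tau_j=\mu(S_j)$. We denote by $\Sigma_j$ the oriented surface $S_j$ with the normalised metric $\tau_j^{-1}\varrho|dz|^2$. Up to isometry, every such surface $\Sigma$ is the entire droplet of a smooth regular potential (Lemma~\ref{Lem_potentials}). We fix one such potential $V_\Sigma$ in each isometry class, and put
\begin{equation}\label{def R}
R_N(\Sigma)=\log\frac{Z_N(V_\Sigma)}{N!}-M_N(V_\Sigma)-\FF(V_\Sigma).
\end{equation}
\end{defn}

\subsection{Connected droplets}

\begin{thm}[\textbf{Free energy for a connected droplet}]\label{Thm_connected}
Let $\beta>0$, and let $V$ be a regular potential with connected droplet and associated surface $\Sigma$. Then, as $N\to\infty$,
\[
\log\frac{Z_N(V)}{N!}=M_N(V)+\FF(V)+R_N(\Sigma)+o(1).
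\]
Equivalently, if two such potentials $V$ and $\widetilde V$ have isometric droplets, then
\[
\log\frac{Z_N(V)}{Z_N(\widetilde V)}=M_N(V)-M_N(\widetilde V)+\FF(V)-\FF(\widetilde V)+o(1).
\]
\end{thm}

Every conformal map defined near a droplet produces an isometric droplet. Thus the theorem determines the free energy along an infinite-dimensional family through each potential. In the simply connected case, this family contains droplets of every analytic shape. The following example starts from the Ginibre potential $|z|^2$.

\begin{cor}[Loewner energy]\label{Cor_Loewner}
Let $\Omega$ be a bounded analytic Jordan domain with Riemann map $\psi:\Omega\to\D$. There is a regular potential $V$ with droplet $\overline\Omega$ and density $|\psi'|^2$. For every such $V$ and every $\beta>0$,
\begin{multline*}
\log\frac{Z_N(V)}{Z_N(|z|^2)}=-\frac\beta2\Big(I_V-\frac34\Big)N^2-\Big(1-\frac\beta4\Big)E_VN\\
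+\frac{I^L(\partial\Omega)}{24}+\frac{(4-\beta)^2}{16\pi\beta}\,\DD(\log|\psi'|)+o(1),
\end{multline*}
where $I^L$ is the Loewner energy.
\end{cor}

This follows from Lemma~\ref{Lem_potentials}, Theorem~\ref{Thm_connected} and Wang's identity $I^L(\partial\Omega)=12(\HH(\overline\Omega)-\HH(\overline\D))$ \cite{Wa19}.

\subsection{Disconnected droplets}

Fix sufficiently small disjoint neighbourhoods $U_j$ of the components $S_j$. For $n=(n_1,\dots,n_m)$ with $\sum_jn_j=N$, let $p_N(n)$ be the probability that each $U_j$ contains exactly $n_j$ particles. For $1\le i,j\le m-1$, define
\[
\CC_{ij}=\DD(\one_{S_i},\one_{S_j}),\qquad x_j=n_j-N\tau_j+\frac{4-\beta}{8\pi\beta}\,\DD(\one_{S_j},L).
\]
The capacitance matrix $\CC$ is positive definite.

\begin{thm}[\textbf{Free energy for an arbitrary regular droplet}]\label{Thm_general}
Let $\beta>0$ and let $V$ be regular. Then
\begin{multline}\label{main formula}
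\log\frac{Z_N(V)\,p_N(n)}{N!}=M_N(V)+\FF(V)+\sum_{j=1}^mR_{n_j}(\Sigma_j)\\
-\frac12\log\det\CC-\beta\pi\,x\cdot\CC^{-1}x+\varepsilon_N(n),
\end{multline}
where $\varepsilon_N(n)\to0$ uniformly for bounded $x$. Moreover, for each $M>0$ we have $\varepsilon_N(n)=O(1+|x|)$ uniformly for $|x|\le M\sqrt N$. If $M$ is large enough, the sum of $p_N(n)$ over this range tends to $1$.
\end{thm}

Theorem~\ref{Thm_connected} is the case $m=1$. For several natural ensembles, all the $\Sigma_j$ are copies of one standard surface.

\begin{cor}[Lemniscate ensembles]\label{Cor_lemniscate}
Let $Q$ be regular with connected droplet $S_Q$. Let $P$ be a monic polynomial of degree $d$ such that $S=P^{-1}(S_Q)$ has $d$ components, and put $V=Q\circ P/d$. If $N=dn_0$ and $n=(n_0,\dots,n_0)$, then for every $\beta>0$,
\[
\frac{Z_N(V)\,p_N(n)}{N!}=\Big(\frac{Z_{n_0}(Q)}{n_0!}\Big)^d\exp\Big(-\Big(1-\frac\beta4\Big)N\mu(\log|P'|^2)+\kappa+o(1)\Big),
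\]
where $\kappa=\FF(V)-d\,\FF(Q)-\frac12\log\det\CC-\beta\pi\,x\cdot\CC^{-1}x$ does not depend on $N$.
\end{cor}

Indeed, $P$ maps each component conformally onto $S_Q$. The function $\zeta$ of $V$ is $\zeta_Q\circ P/d$, so $V$ is regular, and $I_V=I_Q/d$. It remains to apply \eqref{main formula} to $V$ and to $Q$.

One may take $Q=|z|^2$. One may also take the truncated unitary potential with a point charge, in either non-critical regime of strong non-unitarity. Its regularity follows from \cite[Section 6]{BCM26}, where $\zeta$ is shown to have no local minimum off the droplet.

\subsection{Local statistics}

\begin{thm}[\textbf{Local statistics are intrinsic}]\label{Thm_local}
Let $\beta>0$, and let $V$ and $\widetilde V$ be regular. Suppose that $\psi$ is an isometry from a component $\Sigma_j$ of the droplet of $V$ onto the droplet of $\widetilde V$. Let $(z_i)$ be the gas \eqref{gas}, conditioned on particle numbers $n$ with $n-N\tau$ bounded. Let $(w_i)$ be the gas with $n_j$ particles and potential $\widetilde V$. For an arbitrary sequence $a_N\in S_j$, set
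\[
\Xi_N=\{\sqrt N\,\psi'(a_N)(z_i-a_N)\}_i,\qquad \widetilde\Xi_N=\{\sqrt N\,(w_i-\psi(a_N))\}_i .
\]
Then for every real $\phi\in C^1_c(\C)$,
\[
\E\exp\Big(-\sum_{y\in\Xi_N}\phi(y)^2\Big)-\E\exp\Big(-\sum_{y\in\widetilde\Xi_N}\phi(y)^2\Big)\longrightarrow0 .
\]
\end{thm}

Hence one of the two processes converges along a subsequence if and only if the other does, and the limits agree. The points $a_N$ may lie on the boundary, and the conditioning is void when $m=1$. For instance, at every $\beta$ the gas of Corollary~\ref{Cor_Loewner} has the same edge statistics as the Ginibre $\beta$-gas.

\subsection{Related work and discussions}

\begin{rem}[Comparison with the prediction]
In our notation, the prediction of \cite{JMP94,CFTW15} and \cite[Eqs.~(4.5)--(4.9)]{ZW06} consists of Theorem~\ref{Thm_connected} together with an expansion
\begin{equation}\label{conj}
R_N(\Sigma)=c_1N+c_2|\partial\Sigma|\sqrt N-\frac{\chi}{12}\log N+\frac12\log\det(\Sigma^\circ)+c_3\int_\Sigma K+c_4\chi+c_5+o(1).
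\end{equation}
Here $\chi$ is the Euler characteristic, $K$ is the Gaussian curvature, and the $c_i$ depend only on $\beta$. Adding $\frac12\log\det(\Sigma^\circ)$ to $\frac12\HH(S)$ gives the exterior determinant of \cite{ZW06}. The second term of \eqref{def F} is the Dirichlet energy in \cite[Eq.~(4.9)]{ZW06}, where $\beta$ denotes half of ours.

We do not prove \eqref{conj}, and it may fail in a crystalline phase. In particular, our results do not compare two non-congruent connected droplets of constant density.
\end{rem}

Our results do, however, reduce the whole problem to a special case.

\begin{cor}[Reduction to circle domains]\label{Cor_reduction}
Fix $\beta>0$. If \eqref{conj} holds for all connected regular droplets bounded by circles, then it holds for every $\Sigma$. In that case, every regular $V$ satisfies
\begin{multline*}
\log\frac{Z_N(V)}{N!}=M_N(V)+\FF(V)+\sum_{j=1}^m\Big(R_{\lfloor\tau_jN\rfloor}(\Sigma_j)+c_1\{\tau_jN\}\Big)\\
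+\log\bigg(\frac1{\sqrt{\det\CC}}\sum_{(n_1,\dots,n_{m-1})\in\mathbb Z^{m-1}}e^{-\beta\pi\,x\cdot\CC^{-1}x}\bigg)+o(1),
\end{multline*}
where $\{\cdot\}$ is the fractional part.
\end{cor}

\begin{rem}[Earlier results in two dimensions]
For $\beta=2$, expansions through the constant term were obtained for radial potentials in \cite{BKS23,ACC26} and for some models with point charges in \cite{BSY25,BYY26}. For lemniscates, see \cite{By26}. The case of general connected droplets is \cite{BHWY26}; see also \cite{AS26}. For general $\beta$, the sharpest available information at order one is the central limit theorem for linear statistics \cite{LS18,BBNY19}, which is an essential input here. It describes perturbations of $V$ of size $1/N$. In our theorems the two potentials differ at order one, and their droplets need not have the same number of components.
\end{rem}

\begin{rem}[Origin of the method]
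A conformal change of variables turns a ratio of partition functions into the exponential moment of a quadratic form. This idea goes back to Johansson's work on Jordan curves \cite{Joh88}. It has been developed for curves at general $\beta$ in \cite{CJ25,JW26}, and for Jordan domains with a hard wall at $\beta=2$ in \cite{JV23}. On the real line, Shcherbina used changes of variables to prove universality \cite{Sh14}, and the decoupling of several cuts appears in \cite{Sh13,BG24}.

In one dimension, any regular one-cut problem can be mapped to any other. In two dimensions only conformal maps preserve the singularity of the interaction, which is why isometry classes appear.
\end{rem}

\subsection{Outline of the proof}

In Section~\ref{Sec_apriori}, a loop equation shows that linear statistics have bounded moments when the particle numbers are prescribed. In Section~\ref{Sec_conformal}, we map each component to its reference droplet. The gas then becomes a product of independent gases, reweighted by the exponential of a smooth quadratic form. The moment bounds give the uniform integrability of this weight. In Section~\ref{Sec_proof}, we evaluate its Gaussian limit and prove Theorem~\ref{Thm_general}. Theorem~\ref{Thm_local} is proved in Section~\ref{Sec_local} by means of an exact second-moment identity. Appendix~\ref{App} expresses the Fredholm determinant that arises in terms of $\HH$.

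Throughout the proofs we write
\[
q=\frac\beta2,\qquad \alpha=\frac1q-\frac12,\qquad\text{so that}\qquad q\alpha=1-\frac\beta4,\qquad \frac{q\alpha^2}{8\pi}=\frac{(4-\beta)^2}{64\pi\beta}.
\]
We use the following form of the central limit theorem of Lebl\'e and Serfaty.

\begin{thm}[{\cite[Theorem 1]{LS18}}]\label{Thm_LS}
Let $V\in C^\infty(\C)$ be regular, equal to $|z|^2$ near infinity, and with connected droplet. For real $f\in C^\infty_c(\C)$, the variable $\sum_if(z_i)-N\mu(f)$ converges in law to a Gaussian with
\[
\text{mean}\quad\alpha\Big(\int_S\Delta f\,dA-\frac{\DD(f,L)}{4\pi}\Big)\qquad\text{and variance}\quad\frac{\DD(f)}{4\pi q}.
\]
\end{thm}

\section{A priori estimates}\label{Sec_apriori}

Let $U=\bigcup_jU_j$. We take the $U_j$ connected, with smooth boundaries and disjoint closures, and so small that $V$ is analytic and $\Delta V>0$ near $\overline U$. The function $\zeta$ vanishes on $S$ and satisfies $\Delta\zeta=\varrho$ on $U\setminus S$. Hence, with $\delta=\operatorname{dist}(\cdot,S)$,
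\begin{equation}\label{zeta}
\zeta=2\varrho\,\delta^2+O(\delta^3),\qquad \zeta\ge c\,\delta^2\qquad\text{on }U .
\end{equation}

\begin{lem}\label{Lem_potentials}
\textup{(a)} Let $S$ be a compact domain with analytic boundary, not necessarily connected. Let $\varrho>0$ be analytic near $S$, with $\int_S\varrho\,dA=1$. Then $\varrho\one_SdA$ is the equilibrium measure of a smooth regular potential equal to $|z|^2$ near infinity.

\textup{(b)} If $V$ is regular, all particles lie in $U$ with probability $1-O(e^{-cN})$.
\end{lem}

\begin{proof}
(a) By the Cauchy--Kovalevskaya theorem, solve $\Delta\zeta=\varrho$ just outside $S$ with zero Cauchy data on $\partial S$. Put $\zeta=0$ on $S$. Extend $\zeta$ as a smooth positive function on $\C\setminus S$, equal to $|z|^2+2G\mu$ near infinity. Then $V=\zeta-2G\mu$ satisfies $\Delta V=\varrho$ near $S$, and the Euler--Lagrange conditions hold.

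(b) The argument is standard; see \cite{Am21}. Given the other particles, $z_1$ has a density $\omega=|p|^\beta e^{-qNV}$, where $p$ is a polynomial of degree $N-1$. On a disc of radius $N^{-1/2}$ centred in $S$, the function $NV$ is harmonic up to $O(1)$. The sub-mean value inequality therefore gives $\omega\le CN$ on $S$. The function $\log|p|^2+2NG\mu$ is subharmonic off $S$ and tends to $-\infty$ at infinity. Hence $\omega\le CNe^{-qN\zeta}$ on $\C$. Since $\zeta\ge c\log(2+|z|)$ off $U$, a union bound completes the proof.
\end{proof}

We take the potentials $V_\Sigma$ as in part (a).

Fix $M>0$ and suppose that $k_j=n_j-N\tau_j$ satisfies $|k|\le M\sqrt N$. Put
\[
N_j=\frac{n_j}{\tau_j},\qquad b=\sum_jN_j\,\mu|_{S_j},\qquad \nu=\sum_{i=1}^N\delta_{z_i}-b,\qquad \zeta_*=N_j\zeta\ \text{ on }U_j .
\]
On the configuration space $\prod_jU_j^{n_j}$ we have $\nu(U_j)=0$ for each $j$. For real $u\in C^\infty(\overline U)$, let $\P^u$ be the probability measure on this space with density proportional to
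\begin{equation}\label{Pu}
\exp\Big(-q\Big[F+\sum_i\zeta_*(z_i)+\nu(u)\Big]\Big),\qquad F=\iint_{z\ne w}G\,d\nu\,d\nu .
\end{equation}

We write $f\equiv g$ if $f-g$ is constant on each $S_j$. We call a measure on $S$ \emph{neutral} if each $S_j$ has mass zero. For smooth $f$, there is a unique neutral measure $\Lambda f$ of finite energy such that
\begin{equation}\label{def Lambda}
2G\Lambda f\equiv f .
\end{equation}
It is $-\frac1{4\pi}\nabla^2\tilde f^S$, where $\tilde f\equiv f$ is chosen so that $\DD(\tilde f,\one_{S_j})=0$ for all $j$. It has a smooth density on $S$ and a smooth density on $\partial S$. If $S$ is connected, then $(\Lambda f)(g)=\DD(f,g)/4\pi$.

Let $\|\cdot\|$ be the norm of $C^{10}(\overline U)$. The aim of this section is the following bound.

\begin{prop}\label{Prop_moments}
If $|k|\le M\sqrt N$ and $\|u\|\le M\sqrt N$, then for every real smooth $f$,
\[
\E^u\big|\nu(f)+(\Lambda f)(u)\big|^4\le C\|f\|^4,
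\]
where $C$ depends only on $V$, $U$, $\beta$ and $M$.
\end{prop}

\subsection{The energy}

Split $G=G^{\rm lr}+G^{\rm sr}$, where $G^{\rm sr}(z)=K_0(\sqrt N|z|)>0$ is the Yukawa kernel. The function $G^{\rm lr}$ is $C^1$, and $G^{\rm lr}(0)=\frac12\log N+O(1)$. Since $\nu$ has mass zero,
\[
\la\nu,G^{\rm lr}\nu\ra=\frac1{2\pi}\int|\widehat\nu(\xi)|^2\,\mathsf w(\xi)^2\,d^2\xi,\qquad \mathsf w(\xi)=\frac1{|\xi|\,(1+|\xi|^2/N)^{1/2}} .
\]
Define the sum of non-negative terms
\[
\En=N+\la\nu,G^{\rm lr}\nu\ra+\sum_{i\ne j}G^{\rm sr}(z_i-z_j)+\sum_i\zeta_*(z_i).
\]
As $G^{\rm sr}*b=O(1)$, we have
\begin{equation}\label{F and H}
F+\sum_i\zeta_*(z_i)=\En-\tfrac12N\log N+O(N).
\end{equation}
Extend $g\in C^2(\overline U)$ to a compactly supported function. The Cauchy--Schwarz inequality in Fourier space then gives
\begin{equation}\label{linear bound}
|\nu(g)|\le C\|g\|_{C^2}\,\En^{1/2}.
\end{equation}
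Finally, tile the plane by squares $\square$ of side $N^{-1/2}$, containing $n_\square$ particles each. Since $G^{\rm sr}\ge c$ between points of the same square,
\begin{equation}\label{boxes}
\sum_\square n_\square^2\le C\En .
\end{equation}

\begin{lem}\label{Lem_energy}
Under the assumptions of Proposition~\ref{Prop_moments}, $\P^u(\En>t)\le e^{CN-qt/2}$. In particular, $\E^u\En^4\le CN^4$.
\end{lem}

\begin{proof}
Each $S_j$ can be partitioned into $n_j$ cells of $b$-mass one and diameter at most $CN^{-1/2}$ \cite{GL17}. Let $b_1,\dots,b_N$ be the restrictions of $b$ to these cells. Place one particle in each cell, independently and with law $b_i$, and label the particles of each component uniformly at random. The resulting law has density at most $(CN)^N/\prod_jn_j!\le e^{CN}$. Under this law, $\zeta_*(z_i)=0$, the variable $\nu(u)$ has mean zero, and $F$ has mean
\[
-\sum_i\la b_i,Gb_i\ra\le-\tfrac12N\log N+CN .
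\]
By Jensen's inequality, the integral of \eqref{Pu} is at least $\exp(\frac q2N\log N-CN)$. By \eqref{linear bound}, $|\nu(u)|\le\frac12\En+CN$. Hence \eqref{F and H} shows that the density of $\P^u$ is at most $e^{CN-q\En/2}$, on a space of volume at most $C^N$.
\end{proof}

The next lemma is a commutator estimate of the kind introduced in \cite{LS18}. We include a short proof for smooth vector fields.

\begin{lem}\label{Lem_commutator}
For a vector field $v\in C^\infty_c(U)$, the quantity
\[
A=\iint_{z\ne w}(v(z)-v(w))\cdot\nabla G(z-w)\,d\nu(z)\,d\nu(w)
\]
satisfies $|A|\le C\|v\|_{C^5}\En$.
\end{lem}

\begin{proof}
The part of the kernel coming from $G^{\rm sr}$ is bounded by $C\|v\|_{C^1}e^{-\sqrt N|z-w|/2}$. The terms involving $b$ contribute $O(N\|v\|_{C^1})$. The pairs of particles contribute at most $C\|v\|_{C^1}\En$, by \eqref{boxes}.

For $G^{\rm lr}$, the diagonal does not contribute. Regard $v$ and $\xi$ as complex numbers, so that $v\cdot\nabla=2\re(v\partial)$. The Fourier transform of $\partial G^{\rm lr}$ is a constant multiple of $\mathsf m(\xi)=\xi^{-1}(1+|\xi|^2/N)^{-1}$. This part of $A$ is therefore bounded by
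\[
C\iint|\widehat v(\xi'-\xi)|\,|\mathsf m(\xi)-\mathsf m(\xi')|\,|\widehat\nu(\xi)|\,|\widehat\nu(\xi')|\,d^2\xi\,d^2\xi' .
\]
Let $\eta=\xi'-\xi$ and $[\xi]=(1+|\xi|^2/N)^{1/2}$. Then
\[
\big|\xi'[\xi']^2-\xi[\xi]^2\big|\le3|\eta|\max([\xi]^2,[\xi']^2)\le C(1+|\eta|)^2[\xi][\xi'].
\]
Hence $|\mathsf m(\xi)-\mathsf m(\xi')|\le C(1+|\eta|)^2\mathsf w(\xi)\mathsf w(\xi')$. Young's inequality bounds the double integral by
\[
C\la\nu,G^{\rm lr}\nu\ra\int|\widehat v(\eta)|(1+|\eta|)^2\,d^2\eta\le C\|v\|_{C^5}\En .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{Prop_moments}}

We may assume that $\|f\|=1$. Since $\Lambda f$ is neutral, we can solve a Neumann problem on each $S_j$ to find a smooth vector field $v$ with
\begin{equation}\label{def v}
\int v\cdot\nabla g\,db=N(\Lambda f)(g)\qquad\text{for all }g .
\end{equation}
By Schauder estimates, $v$ extends to $C^\infty_c(U)$ with $\|v\|_{C^5}\le C$. Let $\VV=\sum_iv(z_i)\cdot\nabla_{z_i}$. Writing $\sum_i\delta_{z_i}=\nu+b$, we find
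\[
\VV F=A+\nu(\varphi),\qquad \varphi(z)=2\int v(w)\cdot\nabla_wG(z-w)\,db(w)=2N\,G\Lambda f(z).
\]
Since $\nabla\zeta=0$ on $S$, we also have $\VV\sum_i\zeta_*(z_i)=\nu(v\cdot\nabla\zeta_*)$.

We claim that $\nu(\varphi+v\cdot\nabla\zeta_*)=N\nu(f)+O(\En)$. By \eqref{def Lambda}, there is a locally constant function $c$ on $U$ such that
\[
e=\varphi+v\cdot\nabla\zeta_*-Nf-c
\]
vanishes on $S$. Let $\mathrm n$ be the outward normal. By \eqref{def v}, the density of $N\Lambda f$ on $\partial S_j$ is $N_j\varrho\,(v\cdot\mathrm n)/\pi$. Hence the normal derivative of $\varphi$ jumps by $-4N_j\varrho\,(v\cdot\mathrm n)$ across $\partial S_j$. By \eqref{zeta}, the normal derivative of $v\cdot\nabla\zeta_*$ jumps by the opposite amount. Thus $e$ and $\nabla e$ vanish on $\partial S$, and $|e|\le CN\delta^2\le C\zeta_*$ on $U$. Since $\nu(c)=0$, the claim follows.

Next, \eqref{def v} and \eqref{linear bound} give
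\[
\VV\nu(u)=N(\Lambda f)(u)+\nu(v\cdot\nabla u)=N(\Lambda f)(u)+O(\En).
\]
Put $\Phi=\nu(f)+(\Lambda f)(u)$. Combining the above with Lemma~\ref{Lem_commutator}, we obtain
\[
Y:=\sum_i\operatorname{div}v(z_i)-q\,\VV\Big[F+\sum_i\zeta_*(z_i)+\nu(u)\Big]=-qN\Phi+O(\En).
\]
The density of $\P^u$ belongs to $W^{1,1}$ for every $\beta>0$. Integration by parts therefore gives $\E^u[Y\Phi^3]=-\E^u[\VV\Phi^3]$. Since $|\VV\Phi|\le CN$,
\[
\E^u\Phi^4\le C\,\E^u\Phi^2+C\,\E^u\big[|\Phi|^3\En/N\big].
\]
H\"older's inequality and Lemma~\ref{Lem_energy} give $\E^u\Phi^4\le C$. \qed

\medskip

Suppose that $\|u\|$ stays bounded. Applying the proposition to a Fourier basis on a large torus, we see that
\begin{equation}\label{tight}
\text{the laws of $\nu$ under $\P^u$ are tight in the Sobolev space $H^{-s}$,}\qquad s=13 .
\end{equation}

\section{Conformal mapping method: comparison with independent gases}\label{Sec_conformal}

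Let $V_j=V_{\Sigma_j}$. Denote its droplet by $S_j'$, its density by $\varrho_j$, and its function $\zeta$ by $\zeta_j$. An isometry $\Sigma_j\to S_j'$ is conformal. As the boundaries are analytic, it extends univalently to a neighbourhood of $\overline{U_j}$, provided $U_j$ is small. We write $\psi$ for the map on $U$ made up of these extensions. By analyticity,
\begin{equation}\label{isometry}
\varrho=\tau_j\,(\varrho_j\circ\psi)\,|\psi'|^2,\qquad \zeta=\tau_j\,\zeta_j\circ\psi\qquad\text{on }U_j .
\end{equation}
The second identity holds because the difference of its two sides is harmonic on $U_j$ and vanishes on $S_j$. Put $\ell=\log|\psi'|^2$, and $L_0=\log\varrho_j\circ\psi$ on $U_j$. Then $L=L_0+\ell+\log\tau_j$ on $U_j$.

Define
\[
G_0(z,w)=\begin{cases}-\log|\psi(z)-\psi(w)|&\text{if $z,w$ lie in the same $U_j$},\\ 0&\text{otherwise},\end{cases}\qquad B=G-G_0 .
\]
The kernel $B$ is smooth on $\overline U\times\overline U$ and harmonic in each variable, and $B(z,z)=\ell(z)/2$.

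Take $m$ independent gases, the $j$th having $n_j$ particles and potential $V_j$. Condition the $j$th gas to lie in $\psi(U_j)$, and pull it back to $U_j$ by $\psi$. We denote the resulting law on $\prod_jU_j^{n_j}$ by $\P_0$.

To account for $k\ne0$, put
\[
\sigma=b-N\mu=\sum_j\frac{k_j}{\tau_j}\,\mu|_{S_j},\qquad h=2G\sigma-\frac{k_j}{\tau_j}\,\zeta\quad\text{on }U_j .
\]
On $U_j$ we have $\Delta h=-(k_j/\tau_j)\varrho$. Hence $h$ is smooth, $\|h\|\le C|k|$, and
\begin{equation}\label{Dh}
D(h)=-\sum_jk_j=0,\qquad\text{where}\quad D(f):=\int_S\Delta f\,dA .
\end{equation}
Finally, for smooth $u$, let
\[
W_u=-q\la\nu,B\nu\ra-q\,\nu(u+\alpha\ell).
\]

\begin{prop}\label{Prop_comparison}
For every $u$ we have $\P^u=e^{W_u}\P_0/\E_0e^{W_u}$. The gas \eqref{gas} conditioned on the particle numbers $n$ has law $\P^h$. Moreover, uniformly for $|k|\le M\sqrt N$,
\begin{multline}\label{comparison}
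\log\frac{Z_N(V)\,p_N(n)}{N!}=M_N(V)+\sum_j\big(\FF(V_j)+R_{n_j}(\Sigma_j)\big)\\
-q\la\sigma,G\sigma\ra-q\alpha\,\sigma(L)+\log\E_0e^{W_h}+O\Big(\frac{1+|k|^2}N\Big).
\end{multline}
\end{prop}

\begin{proof}
We have $\sum_i\delta_{z_i}-N\mu=\nu+\sigma$, and $V=\zeta-2G\mu+\mathsf C$. Therefore
\begin{align}
\sum_{i\ne j}G(z_i-z_j)+N\sum_iV(z_i)&=N^2I_V+\iint_{z\ne w}G\,d(\nu+\sigma)^{\otimes2}+N\sum_i\zeta(z_i)\notag\\
&=N^2I_V+F+\sum_i\zeta_*(z_i)+\nu(h)+\la\sigma,G\sigma\ra .\label{splitting}
\end{align}
This identifies the conditioned gas with $\P^h$.

Apply the first line of \eqref{splitting} to each $V_j$, and change variables by $\psi$. By \eqref{isometry}, the unnormalised density of $\P_0$ is
\[
\exp\Big(-q\sum_jn_j^2I_{V_j}-q\Big[\iint_{z\ne w}G_0\,d\nu\,d\nu+\sum_i\zeta_*(z_i)\Big]+\sum_i\ell(z_i)\Big).
\]
By Lemma~\ref{Lem_potentials}~(b), its integral is $(1+O(e^{-cN}))\prod_jZ_{n_j}(V_j)$. Now
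\[
F=\iint_{z\ne w}G_0\,d\nu\,d\nu+\la\nu,B\nu\ra-\frac12\sum_i\ell(z_i).
\]
Since $1-q/2=q\alpha$, the ratio of \eqref{Pu} to the last density is
\[
\exp\Big(q\sum_jn_j^2I_{V_j}-q\alpha\,b(\ell)+W_u\Big).
\]
This proves the first assertion. There are $N!/\prod_jn_j!$ ways to assign the particles to the components, so
\begin{multline*}
\log\frac{Z_N(V)p_N(n)}{N!}+qN^2I_V=\sum_j\Big(\log\frac{Z_{n_j}(V_j)}{n_j!}+qn_j^2I_{V_j}\Big)\\
-q\la\sigma,G\sigma\ra-q\alpha\,b(\ell)+\log\E_0e^{W_h}+O(e^{-cN}).
\end{multline*}
To obtain \eqref{comparison}, insert \eqref{def R} and use
\begin{gather*}
b(\ell)=NE_V+\sigma(L)-\sum_jn_j(E_{V_j}+\log\tau_j),\\
\sum_jn_j\log\frac{n_j}{\tau_j}=N\log N+O\Big(\frac{|k|^2}N\Big).\qedhere
\end{gather*}
\end{proof}

\section{Proof of Theorems~\ref{Thm_connected} and \ref{Thm_general}}\label{Sec_proof}

\subsection{The Gaussian limit}

Let $\Lambda_0f$ be the neutral measure with $2G_0\Lambda_0f\equiv f$. It is the pull-back of the measures \eqref{def Lambda} for the droplets $S_j'$. Put $\lambda_0=\Lambda_0L_0$. Then
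\begin{equation}\label{ref energy}
q\alpha^2\la\lambda_0,G_0\lambda_0\ra=\sum_j\Big(\FF(V_j)-\frac12\HH(S_j')\Big).
\end{equation}

The functional $D$ is conformally invariant. Apply Theorem~\ref{Thm_LS} and \eqref{tight} to each reference gas. It follows that, under $\P_0$, the field $\nu$ converges in law in $H^{-s}$ to a Gaussian field $X$ with
\[
\E X(f)=m_0(f),\quad m_0=\alpha(D-\lambda_0),\qquad \operatorname{Cov}(X(f),X(g))=\frac1q(\Lambda_0f)(g).
\]

\begin{prop}\label{Prop_Gaussian}
Let $N\to\infty$ with $|k|\le M\sqrt N$. Let $u=u_N$ range over a bounded subset of $C^\infty(\overline U)$, with $D(u)=0$. Then the variables $e^{W_u}$ are uniformly integrable under $\P_0$, and
\[
\log\E_0e^{W_u}=-\frac12\log\det(I+2B\Lambda_0)+q\la\theta,G\theta\ra-q\alpha^2\la\lambda_0,G_0\lambda_0\ra+o(1),
\]
where $\theta=\Lambda(u+\alpha L)$.
\end{prop}

\begin{proof}
Passing to a subsequence, we may assume that $u_N\to u$ in $C^\infty(\overline U)$. Put $y=u+\alpha\ell$. Since $B$ is smooth, $W_{u_N}$ converges in law under $\P_0$ to
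\[
W=-q\la X,BX\ra-qX(y).
\]
By \eqref{tight}, the variables $W_{u_N}$ are also tight under $\P^{u_N}$. By Proposition~\ref{Prop_comparison},
\[
\E_0\big[e^{W_{u_N}}\one_{\{W_{u_N}>t\}}\big]=\P^{u_N}(W_{u_N}>t)\;\E_0e^{W_{u_N}} .
\]
Choosing $t$ so that the probability is at most $1/2$ gives $\E_0e^{W_{u_N}}\le2e^t$. Letting $t\to\infty$ then gives uniform integrability. Hence $\E_0e^{W_{u_N}}\to\E e^W<\infty$.

We now compute $\E e^W$. Diagonalise the trace class form $B$ with respect to the covariance of $X$. Since $\E e^W$ is finite, all eigenvalues of $I+2B\Lambda_0$ are positive. Completing the square gives
\begin{equation}\label{square}
\log\E e^W=-\frac12\log\det(I+2B\Lambda_0)-q\Big(\la m_0,Bm_1\ra+\frac12(m_0+m_1)(y)\Big),
\end{equation}
where $m_1$ is the unique solution of $m_1=m_0-\Lambda_0(2Bm_1+y)$.

We claim that $m_1=\alpha D-\theta$. Since $B$ is harmonic in each variable, $BD=0$. By the definitions of $\theta$ and $\lambda_0$,
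\begin{equation}\label{y}
y\equiv u+\alpha L-\alpha L_0\equiv2G\theta-2\alpha G_0\lambda_0 .
\end{equation}
Thus $2B(\alpha D-\theta)+y\equiv2G_0(\theta-\alpha\lambda_0)$. Applying $\Lambda_0$ gives $\theta-\alpha\lambda_0=m_0-(\alpha D-\theta)$, which proves the claim.

Next, $D(y)=0$, because $\ell$ is harmonic. The measures $\theta$ and $\lambda_0$ are neutral, so \eqref{y} gives
\begin{align*}
\la m_0,Bm_1\ra&=\alpha\la\lambda_0,B\theta\ra,\\
\tfrac12(m_0+m_1)(y)&=-\tfrac12(\alpha\lambda_0+\theta)(y)=-\alpha\la\lambda_0,B\theta\ra-\la\theta,G\theta\ra+\alpha^2\la\lambda_0,G_0\lambda_0\ra .
\end{align*}
Substituting into \eqref{square} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm_general}}

Let $\theta=\Lambda(h+\alpha L)$. We first compute its energy. The measure $\lambda=-\frac1{4\pi}\nabla^2L^S$ has total mass zero, and
\[
2G\lambda=L+\text{const}\ \text{ on }S,\qquad \la\lambda,G\lambda\ra=\frac{\DD(L)}{8\pi},\qquad \lambda(S_j)=\frac{\DD(\one_{S_j},L)}{4\pi}.
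\]
Hence $\eta=\sigma+\alpha\lambda$ has total mass zero, $\eta(S_j)=x_j$ for $j<m$, and $2G\eta\equiv h+\alpha L$.

The measure $\eta-\theta$ has the same masses as $\eta$, and its potential is constant on each $S_j$. It is therefore orthogonal to the neutral measure $\theta$. It equals $-\frac1{4\pi}\nabla^2\big(\sum_{j<m}c_j\one_{S_j}\big)^S$ with $\CC c=4\pi x$, so its energy is $2\pi\,x\cdot\CC^{-1}x$. Consequently,
\begin{equation}\label{theta energy}
\la\theta,G\theta\ra=\la\sigma,G\sigma\ra+\alpha\,\sigma(L)+\frac{\alpha^2}{8\pi}\DD(L)-2\pi\,x\cdot\CC^{-1}x .
\end{equation}
In Appendix~\ref{App} we prove that
\begin{equation}\label{det identity}
\log\det(I+2B\Lambda_0)=\sum_j\HH(S_j')-\HH(S)+\log\det\CC .
\end{equation}

Suppose that $x$, and hence $k$, is bounded. By \eqref{Dh}, Proposition~\ref{Prop_Gaussian} applies with $u=h$. Combining it with \eqref{comparison}, \eqref{ref energy}, \eqref{theta energy} and \eqref{det identity} gives \eqref{main formula} with $\varepsilon_N(n)\to0$.

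Now suppose only that $|k|\le M\sqrt N$. By Proposition~\ref{Prop_Gaussian}, $\log\E_0e^{W_0}=O(1)$. By Proposition~\ref{Prop_moments}, for $0\le t\le1$,
\[
\frac d{dt}\log\E_0e^{W_{th}}=-q\,\E^{th}\nu(h)=qt\,(\Lambda h)(h)+O(|k|).
\]
Integrating in $t$, we obtain
\[
\log\E_0e^{W_h}=q\la\Lambda h,G\Lambda h\ra+O(1+|k|)=q\la\theta,G\theta\ra+O(1+|k|).
\]
Together with \eqref{comparison} and \eqref{theta energy}, this gives $\varepsilon_N(n)=O(1+|x|)$.

For the last assertion, restrict the gas to $U^N$ by Lemma~\ref{Lem_potentials}~(b), and form $\nu$ and $\En$ with $N\mu$ in place of $b$. The estimates \eqref{F and H} and \eqref{linear bound} remain valid. The lower bound on the partition function in the proof of Lemma~\ref{Lem_energy} also remains valid: use \eqref{splitting} for one choice of $n$ with $k$ bounded. Hence $\En\le CN$ with probability tending to one. On this event, \eqref{linear bound} with $g=\one_{U_j}$ shows that $U_j$ contains $N\tau_j+O(\sqrt N)$ particles. \qed

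\medskip

For $m=1$ we have $p_N(N)\to1$, and the terms involving $\CC$ are absent. This proves Theorem~\ref{Thm_connected}.

\subsection{Proof of Corollary~\ref{Cor_reduction}}

By Koebe's theorem, each $S_j$ is conformally equivalent to a compact domain bounded by circles, and the map extends analytically across the boundary. By Lemma~\ref{Lem_potentials}~(a), $\Sigma_j$ is therefore isometric to a regular droplet bounded by circles. Theorem~\ref{Thm_connected} transfers \eqref{conj} from that droplet to $\Sigma_j$.

In particular, $R_{N+1}(\Sigma_j)-R_N(\Sigma_j)\to c_1$. Hence
\[
\sum_jR_{n_j}(\Sigma_j)-\sum_j\big(R_{\lfloor\tau_jN\rfloor}(\Sigma_j)+c_1\{\tau_jN\}\big)
\]
tends to zero for bounded $x$, and is $O(1+|x|)$ for $|x|\le M\sqrt N$. We now exponentiate \eqref{main formula} and sum over $n$. The Gaussian factor controls the tails uniformly in $N$, and the theta sum is bounded below. \qed

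\section{Proof of Theorem~\ref{Thm_local}}\label{Sec_local}

By Lemma~\ref{Lem_potentials}, we may replace $\widetilde V$ by a smooth potential with the same equilibrium measure, at the cost of $o(1)$ in total variation. We take this potential as $V_j$, and the given isometry as $\psi$ on $U_j$. The idea is to show that, under $\P_0$, local observables are asymptotically independent of the field $\nu$. The weight $e^{W_h}$ then has no effect on them.

\begin{lem}\label{Lem_independence}
Consider a gas with $N$ particles as in Theorem~\ref{Thm_LS}, conditioned to lie in $U$. Let $\mathcal O=\mathcal O_N$ be $C^1$ observables with $|\mathcal O|\le1$ and $\E\sum_i|\nabla_{z_i}\mathcal O|=o(N)$. Then for every real smooth $f$,
\[
\E\big[\mathcal Oe^{i\nu(f)}\big]-\E\,\mathcal O\;\E e^{i\nu(f)}\longrightarrow0 .
\]
\end{lem}

\begin{proof}
Since $S$ is connected, each component of $\widehat\C\setminus S$ is simply connected. Hence there is a smooth $g$ with $\re g=f$ such that $g^S$ is holomorphic off $S$. Choose $v\in C_c^\infty(U)$ with $v=\bar\partial g/\varrho$ on $S$. Write the density of the gas as $e^{-H}$, and put
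\[
Y=\sum_ie^H\partial_i\big(v(z_i)e^{-H}\big),\qquad T=\nu(g)-\E\nu(g),\qquad J=\int_S|\bar\partial g|^2\,dA .
\]
Integration by parts gives
\begin{equation}\label{ibp}
\E[Y\Psi]=-\E\sum_iv(z_i)\,\partial_i\Psi .
\end{equation}

Off the diagonals, $\partial_i\bar\partial_lH=qN\varrho(z_i)\delta_{il}$. Therefore
\[
\bar\partial_lY=e^H\partial_l\big(\bar\partial v(z_l)e^{-H}\big)-qN(v\varrho)(z_l).
\]
Two integrations by parts now give the exact identity
\begin{equation}\label{Bochner}
\E|Y|^2=\E\sum_i\big(qN\varrho|v|^2+|\bar\partial v|^2\big)(z_i).
\end{equation}
These steps are justified for every $\beta>0$, since $Y$ is bounded and the integrands are $O(|z_i-z_l|^{\beta-1})$ near the diagonals. Formula \eqref{Bochner} is an instance of the Bochner--Kodaira identity that underlies \cite{Ho65}.

By \eqref{Bochner} and \eqref{ibp}, we have $N^{-2}\E|Y|^2\to qJ$ and $N^{-1}\E[Y\overline T]\to-J$. By Theorem~\ref{Thm_LS} and the moment bound of Proposition~\ref{Prop_moments},
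\[
\E|T|^2\to\frac1{4\pi q}\int_\C|\nabla g^S|^2\,d^2z=\frac1q\int_\C|\bar\partial g^S|^2\,dA=\frac Jq .
\]
Here we used that the Jacobian of $g^S$ has integral zero. It follows that
\[
\E|Y/N+qT|^2\to qJ-2qJ+qJ=0 .
\]

Since $\re T=\nu(f)-\E\nu(f)$, we set $\Psi_t=\mathcal Oe^{it\re T}$. Apply \eqref{ibp} and its complex conjugate version to $\Psi_t$, and replace $Y/N$ by $-qT$. The derivatives of $\mathcal O$ contribute $o(1)$. We obtain, uniformly for $0\le t\le1$,
\[
\E[\Psi_t\re T]=it\gamma\,\E\Psi_t+o(1),\qquad \gamma=\frac1q\re\int v\,\partial f\,d\mu .
\]
Thus $\frac d{dt}\E\Psi_t=-t\gamma\,\E\Psi_t+o(1)$, and $\E\Psi_1=e^{-\gamma/2}\,\E\,\mathcal O+o(1)$. Comparing with the case $\mathcal O=1$ proves the lemma.
\end{proof}

We apply the lemma to the $j$th reference gas, with
\[
\mathcal O=\exp\Big(-\sum_{z_i\in U_j}\phi\big(\sqrt N(\psi(z_i)-\psi(a_N))\big)^2\Big).
\]
Only particles within distance $C/\sqrt N$ of $a_N$ contribute. Let $n_{\rm loc}$ be their number. By \eqref{boxes} and Lemma~\ref{Lem_energy}, $\E\,n_{\rm loc}=O(\sqrt N)$ under both $\P_0$ and $\P^h$. The Cauchy--Schwarz inequality and the boundedness of $te^{-t^2}$ give
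\[
\sum_i|\nabla_{z_i}\mathcal O|\le C\sqrt{Nn_{\rm loc}} ,
\]
so the hypothesis of the lemma holds.

The other reference gases are independent of $\mathcal O$. Hence the conclusion of the lemma holds under $\P_0$ for all smooth $f$ on $\overline U$. Since $\nu$ is tight in $H^{-s}$, the variables $\mathcal O$ and $\nu$ are asymptotically independent. By the uniform integrability in Proposition~\ref{Prop_Gaussian},
\[
\E^h\mathcal O=\frac{\E_0[\mathcal Oe^{W_h}]}{\E_0e^{W_h}}=\E_0\mathcal O+o(1).
\]
The right-hand side is the Laplace functional of $\widetilde\Xi_N$, up to $o(1)$.

Finally, replace $\psi(z_i)-\psi(a_N)$ by $\psi'(a_N)(z_i-a_N)$ in $\mathcal O$. This changes each relevant argument of $\phi$ by $O(N^{-1/2})$. It therefore changes $(\sum\phi^2)^{1/2}$, and hence $\mathcal O$, by $O((n_{\rm loc}/N)^{1/2})$. So $\E^h\mathcal O$ is the Laplace functional of $\Xi_N$, up to $o(1)$. \qed

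\appendix

\section{Proof of the determinant identity \eqref{det identity}}\label{App}

Choose a conformal metric on $\widehat\C$ equal to $\varrho|dz|^2$ near $S$. For each $j$, choose one equal to $\tau_j\varrho_j|dw|^2$ near $S_j'$. Then $\psi$ is an isometry between neighbourhoods of $\partial S_j$ and $\partial S_j'$, and we use it to identify functions on these curves. Lengths and $L^2$ spaces refer to these metrics.

Let $\NN$ be the Neumann jump operator on $L^2(\partial S)$. Its quadratic form is the Dirichlet integral of the harmonic extension to $\widehat\C\setminus\partial S$. Let $\NN_j$ be the corresponding operator for $\partial S_j'$, and put $\NN_0=\bigoplus_j\NN_j$.

The gluing formula of Burghelea, Friedlander and Kappeler \cite[Theorem B$^*$]{BFK92} states that
\[
\HH(S)=\log\frac{\det'\NN}{|\partial S|}+c(\partial S),
\]
where $c(\partial S)$ is the integral over $\partial S$ of a density determined locally by the metric. The cutting curve need not be connected: the formula is the limit $t\downarrow0$ of the gluing formula for the Laplacian shifted by $t$, whose jump operator has one small eigenvalue, asymptotic to $t\operatorname{Area}(\widehat\C)/|\partial S|$. Apply the same formula to each $S_j'$. The local terms cancel, and we get
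\begin{equation}\label{BFK}
\sum_j\HH(S_j')-\HH(S)=\log\Big(\frac{\det'\NN_0}{\det'\NN}\cdot\frac{|\partial S|}{\prod_j|\partial S_j|}\Big).
\end{equation}

Decompose $L^2(\partial S)=\mathsf X\oplus\mathsf Y\oplus\R\one$. Here $\mathsf X$ consists of the functions with mean zero on each $\partial S_j$. The space $\mathsf Y$ consists of the functions that are constant on each $\partial S_j$ and have total mean zero. Let $\Pi$ be the projection onto $\mathsf X$. Let $\widehat\NN$ and $\widehat\NN_0$ be $\NN$ and $\NN_0$ plus the projections onto their kernels.

If $f$ has total mean zero, the single layer potential $Gf$ is harmonic on $\widehat\C\setminus\partial S$, and $\NN Gf=2\pi f$. The same holds for $G_0$ and $\NN_0$ when $f\in\mathsf X$. Hence
\[
\Pi\,\widehat\NN^{-1}\Pi=\Pi\,\widehat\NN_0^{-1}\Pi+\frac1{2\pi}\Pi B\Pi .
\]
In particular, $\widehat\NN^{-1}-\widehat\NN_0^{-1}$ is smoothing. A smoothing perturbation multiplies a zeta-regularised determinant by the corresponding Fredholm determinant. Thus
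\[
\frac{\det'\NN_0}{\det'\NN}=\det\mathsf T,\qquad \mathsf T=\widehat\NN_0^{1/2}\,\widehat\NN^{-1}\,\widehat\NN_0^{1/2}.
\]

The compression of $\mathsf T$ to $\mathsf X$ is $I+\frac1{2\pi}\NN_0^{1/2}B\NN_0^{1/2}$. The range of $B$ consists of functions harmonic in $S$, and on these $\Lambda_0=\NN_0/4\pi$. So this compression has determinant $\det(I+2B\Lambda_0)$. The compression of $\mathsf T^{-1}$ to $\mathsf Y\oplus\R\one$ is $\NN|_{\mathsf Y}\oplus1$, where $\NN|_{\mathsf Y}$ denotes the compression of $\NN$. Jacobi's identity for complementary minors gives
\begin{equation}\label{Jacobi}
\det(I+2B\Lambda_0)=\frac{\det'\NN_0}{\det'\NN}\,\det\NN|_{\mathsf Y}.
\end{equation}

Finally, the symmetric $m\times m$ matrix $(\DD(\one_{S_i},\one_{S_j}))$ has zero row sums. Hence all its principal minors of order $m-1$ equal $\det\CC$. The number $\det\NN|_{\mathsf Y}$ is the product of the non-zero eigenvalues of $(\DD(\one_{S_i},\one_{S_j})/|\partial S_i|)$. This product is the sum of the principal minors of order $m-1$ of that matrix, so
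\[
\det\NN|_{\mathsf Y}=\frac{|\partial S|}{\prod_j|\partial S_j|}\,\det\CC .
\]
Together with \eqref{BFK} and \eqref{Jacobi}, this proves \eqref{det identity}. \qed

\end{document}
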